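\documentclass[preprint]{elsarticle}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\PA}{\ensuremath{\mathrm{PA}}}
\newcommand{\IS}[1]{\ensuremath{\mathrm{I}\Sigma_{#1}}}
\newcommand{\Hs}{\ensuremath{\mathbf{H}}}
\newcommand{\Ht}{\ensuremath{\mathbf{H}^{+}}}
\newcommand{\LK}{\ensuremath{\mathbf{LK}}}
\newcommand{\num}[1]{\overline{#1}}
\newcommand{\Tar}{\mathit{Tar}}
\newcommand{\Sat}{\mathit{Sat}}
\newcommand{\Prov}{\mathit{Pr}}
\newcommand{\dep}{\mathrm{dp}}

\begin{document}

\begin{frontmatter}

\title{Kreisel's conjecture fails when tautologies are axioms}
\author{Claude}
\date{Autonomous unpublished manuscript}

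\begin{abstract}
Kreisel's conjecture states that Peano arithmetic proves $\forall x.\varphi(x)$ whenever it proves all numerical instances of $\varphi$ in a bounded number of steps. We refute the conjecture for Hilbert calculi which admit all propositional tautologies as axioms, such as Enderton's. Earlier counterexamples change the language or the arithmetical axioms; ours changes neither. We prove the whole multiplication table in a bounded number of steps by fixing the quantifier inferences in advance and solving for an unknown quantifier-free formula. It follows that, for fixed $\varphi$, the least number of steps in a proof of $\varphi(\num n)$ is, up to a constant factor, the least $d$ such that $\Sigma_d$-induction proves $\varphi(\num n)$. For calculi with finitely many propositional schemata the conjecture remains open.
\end{abstract}

\begin{keyword}
Proof Theory \sep Kreisel's Conjecture \sep Peano Arithmetic \sep Length of Proofs \sep Lemma Generation
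\end{keyword}

\end{frontmatter}

\section{Introduction}\label{sec.intro}

A short proof about a very large number has no room to inspect that number. It is therefore natural to expect that such a proof contains a general argument. Kreisel's conjecture, Problem~34 in Friedman's list~\cite{Friedman}, makes this expectation precise for Peano arithmetic $\PA$:
\begin{quote}
If there is a $k$ such that $\PA$ proves $\varphi(\num n)$ in at most $k$ steps for every $n$, then $\PA$ proves $\forall x.\varphi(x)$.
\end{quote}
The number of steps depends on the formalization. So the conjecture is a question about the language, the axioms and the logical calculus together.

\smallskip

Several cases are known to be true. Parikh~\cite{Parikh} proved the conjecture when addition and multiplication are ternary predicates, and Miyatake~\cite{Miyatake} admitted a function symbol for addition. Kraj\'{\i}\v{c}ek and Pudl\'ak~\cite{KP} treated finitely axiomatized theories, and Baaz and Pudl\'ak~\cite{BP} the least number principle for existential formulas. Hrube\v{s}~\cite{Hrubes09} proved the conjecture for $\PA$ axiomatized by the least number principle and finitely many equality axioms.

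Closest to our work are the negative results. Yukami~\cite{Yukami} obtained a counterexample after adding infinitely many equations as axioms. Hrube\v{s}~\cite{Hrubes07} refuted the conjecture for $\PA$ with subtraction, for $\PA$ with an uninterpreted function symbol, for $\PA$ with a predicate for the natural numbers, and for a theory of the integers. All these counterexamples modify the language or the arithmetical axioms. A recent account is given in~\cite{SK}.

\smallskip

There are two customary ways of treating propositional logic in a Hilbert calculus. One uses finitely many axiom schemata. The other admits every tautology as an axiom, as in Enderton's textbook~\cite{Enderton}. Buss~\cite{Buss} studied the number of steps in calculi of the second kind, which belong to his \emph{weakly schematic} systems, and extended G\"odel's speed-up theorem to them. To our knowledge Kreisel's conjecture has not been decided for these calculi.

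\smallskip

Our method comes from cut-introduction. Leitsch and Lettmann~\cite{LL}, extending~\cite{HLRW}, compress a proof in two stages. They first prescribe all quantifier inferences of the new proof and leave the matrix of its lemma as a predicate variable $X$. Then they look for a quantifier-free value of $X$ which turns the remaining sequents into tautologies. The size of this solution has no influence on the number of quantifier inferences. Eberhard and Hetzl~\cite{EH} use a similar separation to search for induction formulas.

\smallskip

In this paper we prescribe one quantifier structure for all the equations $\num a\cdot\num b=\num{ab}$ and show that the resulting problem for $X$ has a solution for all $a\ge 1$ and $b\ge 0$. The solution rests on the fact that a word which overlaps itself is periodic. For $\PA$ with tautologies as axioms we obtain the following results.
\begin{itemize}
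\item The true numerical instances of any $\Sigma_1$-formula have proofs with a bounded number of steps. Hence Kreisel's conjecture is false, even in Parikh's language with successor as the only unary function symbol.
\item For an arbitrary formula $\varphi$, the least number of steps in a proof of $\varphi(\num n)$ is determined, up to a constant factor, by the amount of induction that $\varphi(\num n)$ requires.
\end{itemize}
The bounded proof of the addition table and the passage from multiplication to $\Sigma_1$-formulas by Matiyasevich's theorem are known; see~\cite{Yukami,Hrubes07}. The new step is the bounded proof of the multiplication table. We do not decide the conjecture for calculi with finitely many propositional schemata. For those our result bounds the number of all steps except the propositional ones.

\smallskip

Section~\ref{sec.notation} fixes the calculi, and Section~\ref{sec.example} explains why multiplication is harder than addition. Section~\ref{sec.infra} introduces derivations with placeholders. In Section~\ref{sec.schematic} we set up the problem for $X$, and in Section~\ref{sec.solution} we solve it. Section~\ref{sec.sigma} contains the refutation of the conjecture. In Section~\ref{sec.compression} we prove matching lower and upper bounds for arbitrary formulas.

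\section{Preliminaries and Notation}\label{sec.notation}

The language $L$ consists of $0,S,+,\cdot$ and $=$. We write $S^nt$ for $n$ applications of $S$ to the term $t$, and $\num n$ for $S^n0$. Formulas are built with $\neg,\land,\lor,\to$ and $\forall$; the symbols $\leftrightarrow$ and $\exists$ are abbreviations. By $A[x\backslash t]$ we denote the substitution of $t$ for the free occurrences of $x$ in $A$.

A formula is \emph{prime} if it is an atom or has the form $\forall x.A$. A \emph{tautology} is a formula which is true under every assignment of truth values to prime formulas. Here different prime formulas are independent of each other. In particular, $0=0$ is not a tautology.

\begin{definition}[The calculi]\label{def.calculi}
The calculus $\Hs$ has a finite complete set of propositional axiom schemata, the axioms
\begin{align*}
&\forall x.A\to A[x\backslash t] && \text{($t$ free for $x$ in $A$)},\tag{Q1}\\
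&\forall x.(A\to B)\to(A\to\forall x.B) && \text{($x$ not free in $A$)},\tag{Q2}
\end{align*}
and the rules of modus ponens and generalization. The calculus $\Ht$ has, in addition, all tautologies as axioms.
\end{definition}

A quantifier always has the smallest possible scope. The axioms of $\PA$ are a finite set $\mathcal B$ of sentences and all induction axioms
\[
A[x\backslash 0]\to\bigl(\forall x.(A\to A[x\backslash Sx])\to\forall x.A\bigr).
\]
The sentences in $\mathcal B$ say that $=$ is an equivalence relation respected by $S,+,\cdot$, that $S$ is injective and omits $0$, and that $+$ and $\cdot$ satisfy their recursion equations.

A proof is a sequence of formulas, and its \emph{steps} are the members of this sequence. For a theorem $A$ of $\PA$ we denote by $\ell(A)$ the least number of steps in an $\Ht$-proof of $A$ from the axioms of $\PA$. The fragment of $\PA$ with induction for $\Sigma_d$-formulas is called $\IS d$, and $\rho(A)$ is the least $d\ge1$ such that $\IS d$ proves $A$.

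\smallskip

All results and proofs apply also to Parikh's language $L^*$. There $+$ and $\cdot$ are replaced by ternary predicates, and $\mathcal B$ also says that these are graphs of total functions. In $L^*$ we read $r+s=t$ and $r\cdot s=t$, for terms $r,s,t$, as atoms. Longer expressions with $+$ and $\cdot$ are the usual abbreviations.

\section{A Motivating Example}\label{sec.example}

The direct proof of $\num a+\num b=\num{a+b}$ uses the recursion equation $b$ times. It is shorter to prove
\[
\forall z.\,(z+\num b=S^bz)
\]
by induction on $z$. The induction step uses only that $S^bSz$ and $SS^bz$ are the same term. So the number of steps does not depend on $b$.

For multiplication, let $c=ab$. We would like to compute $ab$ by a loop which starts in the state $(b,0)$ and passes from $(u+1,v)$ to $(u,v+a)$. We need an invariant $X(u,v)$ with the properties
\[
X(\num b,0),\qquad X(Su,v)\to X(u,S^av),\qquad X(0,v)\to v=\num c .
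\]
The formula $v+\num a\cdot u=\num c$ is of no use, since for it the first property is the claim itself. We could also list the states of the loop by
\[
\bigvee_{j=0}^b\bigl(u=\num j\land v=\num{c-aj}\bigr).
\]
But the direct proof of the second property then applies axioms of $\mathcal B$ to each disjunct separately. In Section~\ref{sec.solution} we replace the equations in this list by formulas which behave correctly for propositional reasons.

\section{Proof-Theoretic Infrastructure}\label{sec.infra}

To bound the number of steps in a family of proofs, we obtain all of them from one derivation. For this purpose we extend the language by \emph{placeholders}: new constants, unary function symbols and predicate symbols. They do not occur in the final proofs.

\begin{definition}[Schematic derivation]\label{def.schematic}
Let $H_1,\ldots,H_r$ and $C$ be sentences of the extended language. A \emph{schematic derivation} of the sequent $H_1,\ldots,H_r\vdash C$ is an $\Hs$-proof of $C$ from $H_1,\ldots,H_r$, the set $\mathcal B$, and the induction axioms of the extended language.
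\end{definition}

There are no equality axioms for the placeholders. By the completeness of $\Hs$, any first-order argument from these premises which treats $=$ as an ordinary predicate yields a schematic derivation. Such an argument may instantiate theorems of $\PA$ with terms that contain placeholders. It may not, without a further hypothesis, replace equals by equals in the argument of a placeholder.

\begin{definition}[Instantiation]\label{def.instantiation}
An \emph{instantiation} $\theta$ for a schematic derivation $\delta$ assigns
\begin{itemize}
\item a numeral to each placeholder constant,
\item an expression $\lambda z.S^az$ to each placeholder function symbol, and
\item an expression $\lambda\vec z.D$ to each placeholder predicate symbol. Here $D$ is a formula without placeholders, its free variables are among $\vec z$, and no variable occurring in $\delta$ is bound in $D$.
\end{itemize}
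We write $t\theta$ and $A\theta$ for the results of carrying out these replacements.
\end{definition}

\begin{lemma}\label{lem.instantiation}
Let $\delta$ be a schematic derivation of $H_1,\ldots,H_r\vdash C$ with $k$ steps, and let $\theta$ be an instantiation for $\delta$. If all $H_i\theta$ are theorems of $\PA$, then so is $C\theta$, and
\[
\ell(C\theta)\le k+\ell(H_1\theta)+\ldots+\ell(H_r\theta).
\]
\end{lemma}
\begin{proof}
The map $\theta$ commutes with connectives and quantifiers and creates no free variables. The quantifiers that it introduces bind no variable of $\delta$. Hence, for the formulas and terms of $\delta$, we have
\[
(A[x\backslash t])\theta=(A\theta)[x\backslash t\theta],
\]
and $t\theta$ is free for $x$ in $A\theta$ if $t$ is free for $x$ in $A$. So $\theta$ preserves the logical axioms, the induction axioms and both rules, and it fixes the sentences in $\mathcal B$. We apply $\theta$ to each step of $\delta$ and put proofs of the $H_i\theta$ in front.
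\end{proof}

The first argument of Section~\ref{sec.example} now takes the following form.

\begin{lemma}\label{lem.shift}
Let $f$ be a placeholder. The sequent
\[
\forall z.\,(fSz=Sfz)\ \vdash\ \forall z.\,(z+f0=fz)
\]
has a schematic derivation.
\end{lemma}
\begin{proof}
We use induction on $z$. The case $0+f0=f0$ is an instance of a theorem of $\PA$. From $z+f0=fz$ we get $Sz+f0=S(z+f0)=Sfz=fSz$.
\end{proof}

\begin{corollary}\label{cor.addition}
There is a constant $k_+$ such that $\ell(\num a+\num b=\num{a+b})\le k_+$ for all $a,b$.
\end{corollary}
\begin{proof}
We instantiate $f$ by $\lambda z.S^bz$. The hypothesis of Lemma~\ref{lem.shift} becomes $\forall z.\,(S^{b+1}z=S^{b+1}z)$. This sentence has a proof with four steps: reflexivity, (Q1), modus ponens and generalization. By Lemma~\ref{lem.instantiation} we obtain $\forall z.\,(z+\num b=S^bz)$ in a bounded number of steps. Two further steps substitute $\num a$ for $z$.
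\end{proof}

\section{The Schematic Sequent for Multiplication}\label{sec.schematic}

We now fix the quantifier structure of the proof. We use a constant $e$, unary function symbols $f,g$ and a binary predicate symbol $X$ as placeholders. The first three will stand for $\num b$, $S^a$ and $S^c$.

\begin{definition}[Schematic multiplication sequent]\label{def.sequent}
The sequent $\mathcal S(X)$ has the conclusion $f0\cdot e=g0$ and the hypotheses
\begin{align}
&\forall z.\,(fSz=Sfz),\qquad\forall z.\,(gSz=Sgz),\label{h.shift}\\
&X(e,0),\label{h.start}\\
&\forall u\forall v.\,\bigl(g0=g0\land X(Su,v)\to gSu=g0\lor X(u,fv)\bigr),\label{h.step}\\
&\forall v.\,\bigl(g0=g0\land X(0,v)\to v=g0\bigr).\label{h.end}
\end{align}
\end{definition}

The atoms $g0=g0$ and $gSu=g0$ make two arithmetical facts available to propositional reasoning: the first atom is true and the second is false.

\begin{lemma}\label{lem.sequent}
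The sequent $\mathcal S(X)$ has a schematic derivation.
\end{lemma}
\begin{proof}
By \eqref{h.shift} and Lemma~\ref{lem.shift} we have $z+f0=fz$ and $z+g0=gz$ for all $z$. We apply induction to the formula
\[
\Psi(u):=\forall v.\,\bigl(X(u,v)\to v+f0\cdot u=g0\bigr).
\]
If $X(0,v)$ holds, then $v=g0$ by \eqref{h.end}, and so $v+f0\cdot0=g0$. This proves $\Psi(0)$.

Now assume $\Psi(u)$ and $X(Su,v)$. Since $gSu=Su+g0\neq g0$, hypothesis \eqref{h.step} gives $X(u,fv)$. We instantiate $\Psi(u)$ with the term $fv$ and obtain
\[
g0=fv+f0\cdot u=(v+f0)+f0\cdot u=v+f0\cdot Su .
\]
This proves $\Psi(Su)$.

By induction we get $\forall u.\Psi(u)$ and hence $\Psi(e)$. We instantiate $v$ with $0$ and use \eqref{h.start}. The result is $0+f0\cdot e=g0$, which implies the conclusion. At no point have we replaced equals by equals in an argument of $f$, $g$ or $X$.
\end{proof}

What remains is a purely propositional problem, of the kind considered in~\cite{LL}.

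\begin{definition}[Solution]\label{def.solution}
Let $a,b$ be natural numbers, let $c=ab$, and write $P(t)$ for the atom $t=\num c$. A \emph{solution} of $\mathcal S(X)$ for $(a,b)$ is a quantifier-free formula $Y(u,v)$, without placeholders and without variables other than $u,v$, such that
\begin{align*}
&Y(\num b,0),\tag{T1}\\
&P(\num c)\land Y(Su,v)\to P(S^{c+1}u)\lor Y(u,S^av),\tag{T2}\\
&P(\num c)\land Y(0,v)\to P(v)\tag{T3}
\end{align*}
are tautologies.
\end{definition}

\begin{lemma}\label{lem.reduction}
There is a constant $k$ such that $\ell(\num a\cdot\num b=\num{ab})\le k$ whenever $\mathcal S(X)$ has a solution for $(a,b)$.
\end{lemma}
\begin{proof}
Let $Y$ be a solution. In the derivation of Lemma~\ref{lem.sequent} we instantiate
\[
e\mapsto\num b,\qquad f\mapsto\lambda z.S^az,\qquad g\mapsto\lambda z.S^cz,\qquad X\mapsto\lambda uv.Y .
\]
This is admissible because $Y$ has no bound variables. The conclusion becomes $\num a\cdot\num b=\num c$. Each sentence in \eqref{h.shift} gets a proof with four steps, as in Corollary~\ref{cor.addition}. The sentences \eqref{h.start}, \eqref{h.step} and \eqref{h.end} become generalizations of (T1), (T2) and (T3). They have $\Ht$-proofs with one, three and two steps, respectively. The claim follows from Lemma~\ref{lem.instantiation}.
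\end{proof}

\section{Solving the Schematic Sequent}\label{sec.solution}

In this section we fix $a\ge1$, $b\ge0$ and $c=ab$. Note that $b\le c$.

A truth assignment turns the atoms $P(\num0),\ldots,P(\num c)$ into a binary word. We know that the last letter is true, but the other letters are arbitrary. In the same way each term $t$ has a word $P(t),P(St),P(SSt),\ldots$ In place of $t=\num j$ we will say that the word of $t$, shifted by $j$ positions, agrees with the first word on a final segment.

\begin{definition}[Window formula]\label{def.window}
For $0\le j\le l\le c$ and a term $t$ let
\[
W^l_j(t):=\bigwedge_{i=l}^{c}\bigl(P(S^{i-j}t)\leftrightarrow P(\num i)\bigr).
\]
\end{definition}

\begin{lemma}\label{lem.window}
The following formulas are tautologies:
\begin{align*}
&\text{\rm(a)}\quad W^l_j(\num j) && (0\le j\le l\le c),\\
&\text{\rm(b)}\quad W^l_j(St)\to W^l_{j-1}(t) && (1\le j\le l\le c),\\
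&\text{\rm(c)}\quad W^d_d(t)\to W^{d+a}_{d+a}(S^at) && (0\le d\le c-a),\\
&\text{\rm(d)}\quad P(\num c)\land W^l_0(t)\to P(S^ct) && (0\le l\le c),\\
&\text{\rm(e)}\quad P(\num d)\land W^d_d(t)\to P(t) && (0\le d\le c).
\end{align*}
\end{lemma}
\begin{proof}
(a) The terms $S^{i-j}\num j$ and $\num i$ are identical.

(b) The terms $S^{i-j}St$ and $S^{i-(j-1)}t$ are identical, so both sides are the same formula.

(c) The terms $S^{i-(d+a)}S^at$ and $S^{i-d}t$ are identical, so each conjunct on the right is a conjunct on the left.

(d) The conjunct for $i=c$ is $P(S^ct)\leftrightarrow P(\num c)$.

(e) The conjunct for $i=d$ is $P(t)\leftrightarrow P(\num d)$.
\end{proof}

Window formulas are weaker than equations in one important respect: $W^b_j(0)$ can be true under an assignment although $j\neq0$. The loop of Section~\ref{sec.example} may therefore seem to stop $j$ rounds too early, with the result $c-aj$. But in this case the word overlaps itself and has period $j$ on a final segment. The error $aj$ is a multiple of the period, and so it does not affect the truth value of $P$.

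\begin{lemma}[Periodicity]\label{lem.period}
For $0\le j\le b$ the formula
\[
P(\num c)\land W^b_j(0)\to P(\num{c-aj})
\]
is a tautology.
\end{lemma}
\begin{proof}
The conjuncts of $W^b_j(0)$ are $P(\num{i-j})\leftrightarrow P(\num i)$ for $b\le i\le c$. For $0\le r<a$ we have
\[
c\ \ge\ c-rj\ \ge\ ab-(a-1)b\ =\ b .
\]
Hence $P(\num{c-(r+1)j})\leftrightarrow P(\num{c-rj})$ is one of the conjuncts. These $a$ equivalences lead from $P(\num c)$ to $P(\num{c-aj})$.
\end{proof}

\begin{theorem}\label{the.solution}
For $0\le j\le b$ let $Y_j(u,v):=W^b_j(u)\land W^{c-aj}_{c-aj}(v)$. Then
\[
Y(u,v):=\bigvee_{j=0}^{b}Y_j(u,v)
\]
is a solution of $\mathcal S(X)$ for $(a,b)$.
\end{theorem}
\begin{proof}
(T1) The disjunct $Y_b(\num b,0)$ is $W^b_b(\num b)\land W^0_0(0)$. It is a tautology by Lemma~\ref{lem.window}(a).

\smallskip

(T2) Consider an assignment which satisfies $P(\num c)$ and some $Y_j(Su,v)$. If $j=0$, it satisfies $W^b_0(Su)$, and hence $P(S^{c+1}u)$ by Lemma~\ref{lem.window}(d).

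If $j\ge1$, it satisfies $W^b_{j-1}(u)$ by Lemma~\ref{lem.window}(b). Let $d=c-aj$. Then $0\le d\le c-a$, and Lemma~\ref{lem.window}(c) shows that $W^{d+a}_{d+a}(S^av)$ is satisfied. Since $d+a=c-a(j-1)$, the assignment satisfies $Y_{j-1}(u,S^av)$.

\smallskip

(T3) Consider an assignment which satisfies $P(\num c)$ and some $Y_j(0,v)$. By Lemma~\ref{lem.period} it satisfies $P(\num{c-aj})$. By Lemma~\ref{lem.window}(e), with $d=c-aj$, it satisfies $P(v)$.
\end{proof}

\begin{example}
Let $a=b=2$ and write $p_i$ for $P(\num i)$. We check (T3), assuming $p_4$. Each disjunct of $Y(0,v)$ contains a chain of equivalences from $P(v)$ to $p_4$:
\begin{align*}
Y_0(0,v)&\colon\quad P(v)\leftrightarrow p_4,\\
Y_1(0,v)&\colon\quad P(v)\leftrightarrow p_2,\quad p_2\leftrightarrow p_3,\quad p_3\leftrightarrow p_4,\\
Y_2(0,v)&\colon\quad P(v)\leftrightarrow p_0,\quad p_0\leftrightarrow p_2,\quad p_2\leftrightarrow p_4.
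\end{align*}
The last two disjuncts are false in the natural numbers. The proof never has to establish this, because they imply $P(v)$ as well.
\end{example}

\begin{corollary}\label{cor.multiplication}
There is a constant $k_\times$ such that $\ell(\num a\cdot\num b=\num{ab})\le k_\times$ for all natural numbers $a,b$.
\end{corollary}
\begin{proof}
For $a\ge1$ we combine Lemma~\ref{lem.reduction} with Theorem~\ref{the.solution}. For $a=0$ we instantiate the theorem $\forall z.\,(0\cdot z=0)$.
\end{proof}

\section{Generalizing to $\Sigma_1$-Formulas}\label{sec.sigma}

We use Matiyasevich's theorem in its formalized version~\cite{GD}: every $\Sigma_1$-formula $\varphi(\vec x)$ is equivalent in $\PA$ to a formula $\exists\vec y.\,(s=t)$, where $s$ and $t$ are terms of $L$.

\begin{theorem}\label{the.sigma}
For every $\Sigma_1$-formula $\varphi(x_1,\ldots,x_m)$ there is a $k$ such that every true sentence $\varphi(\num{n_1},\ldots,\num{n_m})$ has an $\Ht$-proof in $\PA$ with at most $k$ steps.
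\end{theorem}
\begin{proof}
We apply Matiyasevich's theorem and introduce a variable for each subterm of $s$ and $t$. This shows that $\varphi$ is equivalent in $\PA$ to a formula $\exists\vec y.\,(E_1\land\ldots\land E_r)$, where each $E_i$ has one of the forms
\[
z=0,\qquad z=z',\qquad Sz=z',\qquad z+z'=z'',\qquad z\cdot z'=z''
\]
with variables $z,z',z''$. We fix a proof of
\[
\forall\vec x\,\forall\vec y.\,\bigl(E_1\to(E_2\to\ldots(E_r\to\varphi)\ldots)\bigr).
\]
Given a true instance of $\varphi$, we choose witnesses for $\vec y$ and substitute the numerals for $\vec x$ and $\vec y$. This takes two steps per variable.

Each $E_i$ becomes a true sentence. It is an instance of reflexivity, an entry of the addition table or an entry of the multiplication table. By Corollaries~\ref{cor.addition} and~\ref{cor.multiplication} it has a proof with at most $\max(3,k_+,k_\times)$ steps. We finish with $r$ applications of modus ponens.
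\end{proof}

We can now refute the conjecture. Passing to a stronger theory does not restore it.

\begin{theorem}[Failure of Kreisel's conjecture]\label{the.main}
Let $T$ be $\PA$ or any consistent recursively axiomatized extension of $\PA$. There are a bounded formula $\varphi(x)$ and a number $k$ such that
\begin{enumerate}
\item for every $n$, the sentence $\varphi(\num n)$ has an $\Ht$-proof in $\PA$ with at most $k$ steps, and
\item $T$ does not prove $\forall x.\varphi(x)$.
\end{enumerate}
\end{theorem}
\begin{proof}
We write the usual consistency statement of $T$ in the form $\forall x.\varphi(x)$ with a bounded formula $\varphi$. All its instances are true, so the first claim follows from Theorem~\ref{the.sigma}. The second claim is G\"odel's second incompleteness theorem.
\end{proof}

\begin{remark}
The details of Definition~\ref{def.calculi} are inessential. We have used that the logical axioms and rules not concerning equality are complete and are preserved by instantiations. We have also used that a tautology with at most two quantifiers in front has a proof with a bounded number of steps. Enderton's calculus has these properties, so Theorem~\ref{the.main} holds for it. The theorem also remains true if axioms are added to the calculus, for example the identity scheme $x=y\to t(x)=t(y)$.
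\end{remark}

\begin{remark}
One tautology axiom per proof suffices. We take the conjunction of the boundedly many tautologies used and extract its members by a bounded number of $\Hs$-steps. Moreover, the counterexample does not depend on tautologies being hard to recognize. The formulas (T1)--(T3) for the solutions of Theorem~\ref{the.solution} have size polynomial in $a+b$ and form a set which is decidable in polynomial time.
\end{remark}

For the calculus $\Hs$ we obtain a statement about a measure which, like the quantifier complexity of~\cite{LL}, disregards propositional inferences.

\begin{corollary}\label{cor.schematic}
The sentences $\varphi(\num n)$ of Theorem~\ref{the.main} have $\Hs$-proofs in $\PA$ in which all but at most $k$ steps are propositional axioms or conclusions of modus ponens.
\end{corollary}
\begin{proof}
We replace each tautology by a proof from the propositional schemata.
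\end{proof}

In the language $L^*$ the total number of steps in these proofs cannot be bounded, by Parikh's theorem~\cite{Parikh}. So for $L^*$ the truth of the conjecture is decided by the treatment of propositional logic alone.

\section{Proof Compression}\label{sec.compression}

We now determine how far the proofs of the numerical instances of an arbitrary formula can be compressed.

\begin{theorem}\label{the.exact}
There is a constant $K$ with the following property. For every formula $\varphi(x_1,\ldots,x_m)$ there is a constant $K_\varphi$ such that every sentence $A=\varphi(\num{n_1},\ldots,\num{n_m})$ provable in $\PA$ satisfies
\[
\tfrac12\,\rho(A)-K_\varphi\ \le\ \ell(A)\ \le\ K\rho(A)+K_\varphi .
\]
\end{theorem}

The proof combines Theorem~\ref{the.sigma} with two standard techniques, the removal of inactive subformulas and the use of partial truth definitions; see~\cite{Parikh,Buss,Pudlak}. We give the arguments because the numbers of steps matter.

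\subsection{The Lower Bound}

\begin{lemma}\label{lem.lower}
For every $\varphi$ there is a constant $K'$ such that $\rho(A)\le2\ell(A)+K'$ for all provable numerical instances $A$ of $\varphi$.
\end{lemma}
\begin{proof}
The \emph{shape} of a formula is obtained by replacing every atom by one fixed symbol and deleting the variables after the quantifiers. Substitution of terms does not change the shape.

Let $\pi$ be a proof of $A$ with $k$ steps, and fix a justification for each step. We call a shape \emph{active} if it is the shape of one of the following formulas:
\begin{itemize}
\item a subformula $\forall x.B$ of $\varphi$ or of a sentence in $\mathcal B$,
\item one of the at most two formulas beginning with $\forall$ which are displayed in the schema of an axiom (Q1), an axiom (Q2) or an induction axiom of $\pi$,
\item the conclusion of a generalization in $\pi$.
\end{itemize}
The number $q$ of active shapes is at most $2k+K''$, where $K''$ depends only on $\varphi$.

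We define a translation $B\mapsto B^\circ$. It fixes atoms and commutes with the connectives. It sends $\forall x.B$ to $\forall x.B^\circ$ if the shape of $\forall x.B$ is active, and to $0=0$ otherwise. By induction on $B$ we see that $(B[x\backslash t])^\circ=B^\circ[x\backslash t]$, that no free variables are created, and that a term which is free for $x$ in $B$ is free for $x$ in $B^\circ$.

The translation substitutes formulas for prime formulas uniformly, so it preserves tautologies and modus ponens. By the choice of the active shapes it preserves the other axioms and the generalizations of $\pi$, and it fixes $A$. Hence it turns $\pi$ into a proof $\pi^\circ$ of $A$.

Nested quantifiers in a formula $B^\circ$ come from nested subformulas of $B$ with active shapes. These shapes have different sizes. So quantifiers are nested at most $q$ deep in $\pi^\circ$. Every such formula is logically equivalent to a $\Sigma_{q+1}$-formula. Thus $\IS{q+1}$ proves all induction axioms of $\pi^\circ$, and $\rho(A)\le q+1$.
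\end{proof}

\subsection{The Upper Bound}

The \emph{depth} $\dep(B)$ of a formula $B$ is the maximal nesting of its connectives and quantifiers. We use the usual arithmetization of syntax~\cite{HP}.

\begin{definition}\label{def.provability}
By $\Prov_\varphi(z,\vec x)$ we denote a $\Sigma_1$-formula expressing the following. There is a cut-free proof in the sequent calculus $\LK$ of a sequent $\Gamma\vdash B$, where $B$ is the instance of $\varphi$ at the numerals for $\vec x$, the list $\Gamma$ consists of universal closures of axioms of $\PA$, and all formulas in the proof have depth at most $z$.
\end{definition}

\begin{lemma}\label{lem.depth}
There is a constant $K_0$ with the following property. If $d\ge1$ and $\IS d$ proves $\varphi(\num{n_1},\ldots,\num{n_m})$, then $\Prov_\varphi(\num h,\num{n_1},\ldots,\num{n_m})$ is true for $h=K_0d+\dep(\varphi)$.
\end{lemma}
\begin{proof}
We use two facts from~\cite[Chapter~I]{HP}. The theory $\IS1$ is finitely axiomatizable. There is a $\Sigma_1$-formula $U(y,w)$ such that every $\Sigma_1$-formula in the variable $w$ is equivalent in $\IS1$ to some $U(\num r,w)$.

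By pairing, every $\Sigma_d$-formula in $x$ with parameters is therefore equivalent in $\IS1$ to an instance of
\[
U_d(y,p,x):=\exists z_1\forall z_2\ldots Qz_{d-1}.\,{\pm}U(y,\langle p,x,z_1,\ldots,z_{d-1}\rangle).
\]
Here $p$ codes the parameters, and $U$ is negated if $d$ is even. The formula $U_d$ has depth $O(d)$. So every theorem of $\IS d$ follows logically from a fixed finite set of axioms of $\PA$ and the induction axiom for $U_d$. The closures of these axioms have depth at most $K_0d$ for a suitable $K_0$. The claim follows from the completeness of cut-free $\LK$ and the subformula property.
\end{proof}

Let $Z$ be a binary placeholder, read as ``the formula $y$ is true under the assignment $s$''. Assignments are finite sequences, with value $0$ for the remaining variables. Let $\Theta[Z](y,s)$ be the disjunction of Tarski's clauses. It says that $y$ is an atom which is true under $s$; or $y$ is $\neg y'$ and $Z(y',s)$ fails; or likewise for $\land,\lor,\to$; or $y$ is $\forall v.y'$ and $Z(y',s')$ holds for every $v$-variant $s'$ of $s$.

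\begin{definition}\label{def.tarski}
The formula $\Tar(Z,z)$ says that $Z$ respects $=$ in both arguments, and that $Z(y,s)\leftrightarrow\Theta[Z](y,s)$ holds for all formulas $y$ of depth at most $z$ and all assignments $s$.
\end{definition}

Under the hypothesis $\Tar(Z,e)$ we may replace equals by equals in all formulas containing $Z$. Ordinary reasoning by induction is then available in schematic derivations.

\begin{lemma}\label{lem.reflection}
There is a constant $K_1$, and for every $\varphi$ a constant $K_2$, such that for all $h$ the sentence
\[
R_h:=\forall\vec x.\,\bigl(\Prov_\varphi(\num h,\vec x)\to\varphi(\vec x)\bigr)
\]
is provable in $\PA$, with $\ell(R_h)\le K_1h+K_2$.
\end{lemma}
\begin{proof}
Let $V$ be the set of variables of $\Tar(Z,e)$, and let $\Theta'$ be a variant of $\Theta$ whose bound variables are not in $V$. We need schematic derivations $\delta$ and $\delta_\varphi$ of the two sequents
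\begin{align}
\Tar(Z,e)&\ \vdash\ \Tar(\Theta'[Z],Se),\label{s.next}\\
\Tar(Z,e)&\ \vdash\ \forall\vec x.\,\bigl(\Prov_\varphi(e,\vec x)\to\varphi(\vec x)\bigr).\label{s.sound}
\end{align}

For \eqref{s.next}, note that $\Theta'[Z]$ respects $=$ and agrees with $Z$ on formulas of depth at most $e$. Tarski's clauses refer only to immediate subformulas. Hence $\Theta[\Theta'[Z]]$ agrees with $\Theta'[Z]$ on formulas of depth at most $Se$.

For \eqref{s.sound} we use the usual soundness argument. Induction on formulas of depth at most $e$ shows that $Z$ depends only on the values of the free variables and commutes with substitution. The sentences of $\mathcal B$ of depth at most $e$ are true in the sense of $Z$, by unfolding the clauses. An induction axiom of depth at most $e$, for a formula $y$ and a variable $v$, is true by induction on the value of $v$ in $Z(y,s)$. By induction along the given cut-free proof, each of its sequents is true under every assignment. So the instance of $\varphi$ at the numerals for $\vec x$ is true in the sense of $Z$. We unfold the clauses along the fixed formula $\varphi$ and obtain $\varphi(\vec x)$.

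\smallskip

It remains to iterate $\delta$. Let $\Sat_0(y,s)$ say that $y$ is an atom which is true under $s$. We choose its bound variables outside $V$ and outside $\delta_\varphi$. Then $\Tar(\Sat_0,0)$ has a proof whose number of steps is independent of $\varphi$.

For $i\ge0$ let $\delta_i$ arise from $\delta$ by renaming the variables outside $V$ injectively. The new variables are chosen so that they occur neither in $V$, nor in $\Sat_0$, nor in $\delta_\varphi$, nor in any $\delta_j$ with $j<i$. The renaming fixes the hypothesis of \eqref{s.next} and replaces $\Theta'$ by a variant $\Theta_i$. We put $\Sat_{i+1}:=\Theta_i[\Sat_i]$.

No bound variable of $\Sat_i$ occurs in $\delta_i$ or $\delta_\varphi$. Thus $Z\mapsto\Sat_i$, $e\mapsto\num i$ is an instantiation for both derivations. Let $K_1$ be the number of steps of $\delta$. Lemma~\ref{lem.instantiation}, applied to $\delta_i$, gives
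\[
\ell\bigl(\Tar(\Sat_{i+1},\num{i+1})\bigr)\le\ell\bigl(\Tar(\Sat_i,\num i)\bigr)+K_1 .
\]
We use this inequality $h$ times and then apply Lemma~\ref{lem.instantiation} to $\delta_\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the.exact}]
The lower bound is Lemma~\ref{lem.lower}. For the upper bound let $h=K_0\rho(A)+\dep(\varphi)$. By Lemma~\ref{lem.depth} the sentence $\Prov_\varphi(\num h,\num{n_1},\ldots,\num{n_m})$ is true. By Theorem~\ref{the.sigma} it has a proof whose number of steps is bounded in terms of $\varphi$ alone. By Lemma~\ref{lem.reflection} we can prove $R_h$ in at most $K_1h+K_2$ steps. From these two sentences we obtain $A$ in $2m+1$ further steps. So we can take $K=K_0K_1$.
\end{proof}

This tells us exactly what the hypothesis of Kreisel's conjecture means and what follows from it.

\begin{corollary}\label{cor.rule}
Call $\varphi(x)$ \emph{uniformly provable} if the sentences $\varphi(\num n)$, $n\in\mathbb N$, have $\Ht$-proofs in $\PA$ with a bounded number of steps.
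\begin{enumerate}
\item The formula $\varphi$ is uniformly provable iff there is a $d$ such that $\IS d$ proves $\varphi(\num n)$ for every $n$.
\item Over $\PA$, the sentences $\forall x.\varphi(x)$ with $\varphi$ uniformly provable axiomatize the same theory as the true $\Pi_2$-sentences.
\end{enumerate}
\end{corollary}
\begin{proof}
The first claim is immediate from Theorem~\ref{the.exact}.

A true $\Pi_2$-sentence is equivalent in $\PA$ to $\forall x.\varphi(x)$ for a $\Sigma_1$-formula $\varphi$, and $\varphi$ is uniformly provable by Theorem~\ref{the.sigma}. Conversely, let $\varphi$ be uniformly provable. By the first claim and Lemma~\ref{lem.depth} there is an $h$ such that the $\Pi_2$-sentence $\forall x.\Prov_\varphi(\num h,x)$ is true. By Lemma~\ref{lem.reflection} it implies $\forall x.\varphi(x)$ in $\PA$.
\end{proof}

\section{Conclusion}

We have refuted Kreisel's conjecture for Peano arithmetic, with its usual language and axioms, over calculi which admit all tautologies. One quantifier structure serves for the entire multiplication table. The part of the argument that grows with the factors is contained in the quantifier-free solution of a schematic sequent. As a consequence, the number of steps needed for the numerical instances of a formula measures only the complexity of the induction they require.

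\smallskip

The conjecture remains open for the calculus $\Hs$ with function symbols for both addition and multiplication. Corollary~\ref{cor.schematic} shows that a proof of it cannot rely only on a bound for the number of quantifier, equality and induction steps. A refutation would follow if the work of the tautologies (T1)--(T3) could be done by boundedly many identities between terms built from $0,S,+$ and $\cdot$. We do not know whether this is possible.

\end{document}
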